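# On subvarieties of abelian varieties with bounded Euler characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $Y$ be a $d$-dimensional subvariety of general type of a complex abelian variety, with arbitrary singularities, and let $\chi_Y$ be the Euler characteristic of its perverse intersection complex. We prove $d<\chi_Y$ and $\operatorname{vol}(Y)\le(2\chi_Y)^{12d}$. So the subvarieties with bounded $\chi_Y$ form a birationally bounded family. The same holds for their finite covers. The main step is a bound for the ramification of the conormal Gauß mapping in terms of $\chi_Y$.

**Introduction.** A subvariety $Y$ of an abelian variety $X$ has a conormal variety $\Lambda_Y\subset X\times T_0^*(X)$, and the second projection is its Gauß mapping $\gamma$. Weissauer [We] proved that $\gamma$ is dominant exactly when $Y$ is not stable under a nonzero abelian subvariety, that is, when $Y$ is of general type. By the index formula of [FK], the Euler characteristic $\chi_Y$ of the perverse intersection complex is then positive. It is the dimension of the representation $\omega_Y$ attached to $Y$ in [KrW].

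For a curve, $\chi_Y$ is $2\cdot\text{genus}-2$, and fixing it leaves a single moduli space. We show that $\chi_Y$ has a similar finiteness property in every dimension. It bounds the dimension and the canonical volume of $Y$ (theorem 1), with no condition on the singularities or on $X$. Hence the representations $\omega_Y$ of a given dimension come from finitely many birational families (corollary 1). Also, the volume of a smooth projective variety that is generically finite over such a $Y$ is bounded by its middle Betti number (corollary 2).

For surfaces, bounds of this kind follow from the Bogomolov–Miyaoka–Yau inequality. Cascini and Tasin [CT] bounded the volume of a threefold by its Betti numbers, and the question whether topology bounds the volume in higher dimension is raised in [BCT]. Akdenizli and Memariansorkhabi [AM] proved boundedness for subvarieties with bounded middle intersection cohomology in a fixed ball quotient. They use positivity of the ambient cotangent bundle, which in our case is trivial.

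We deduce theorem 1 from a bound for the total ramification $b$ of $\gamma$ over a general line (theorem 2). For smooth $Y$ this is easy. The identity of Libgober and Wood [LW] gives $b=12\sum_p(p-d/2)^2h^p$, where the numbers $h^p=(-1)^{d-p}\chi(\Omega^p_Y)$ have sum $\chi_Y$ and are nonnegative by [GL]. For singular $Y$ the conormal variety can have cuspidal edges. The characteristic cycle can also have further components, some of which contribute nothing to $\chi_Y$. We therefore replace the identity by a sum rule for variations of Hodge structure on a ruled surface, with one local term for each cluster of colliding critical values. We show that the local terms are nonnegative, and that each ramification point forces one of them to be at least a fixed constant times $\chi_Y^{-8}$.

The sum rule is a Riemann–Roch computation in the style of [Ch]; see [Mo] for related formulas for pencils. Its local terms are modelled on the variance of the spectrum of a singularity, which Hertling [He] related to the $G$-function. Their positivity comes from middle convolution, whose effect on Hodge bundles was determined in [DS].

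In §1 we state the results and reduce them to theorem 2. In §2 we review degrees of Hodge bundles. The sum rule is proved in §3 and the positivity in §4. In §5 we study colliding sheets, and in §6 we prove theorem 2.

## §1 Notations and statement of the results

We work over $\mathbb C$. Let $X$ be an abelian variety of dimension $g$, and put $V=T_0^*(X)$ and $n=g-1$. For an irreducible subvariety $Y\neq X$, let $d(Y)$ be the generic degree of $\gamma:\mathbb P\Lambda_Y\to\mathbb P(V)$. Both spaces have dimension $n$. We call $Y$ *degenerate* if it is stable under a nonzero abelian subvariety. By [We, theorem 1] this is equivalent to $d(Y)=0$.

Throughout, $W$ is an irreducible projective variety of dimension $d\ge1$, and $a:W\to X$ is a finite morphism whose image $Y$ is not degenerate. The main case is $W=Y$. The perverse sheaf $M=a_*IC_W$ underlies a pure rational Hodge module. Write its characteristic cycle as $\sum m_\nu\Lambda_{Y_\nu}$. One of the $Y_\nu$ is $Y$, with multiplicity $\deg(a)$. By [FK],
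$$\chi:=\chi_W=\sum_i(-1)^{i+d}\dim IH^i(W)=\sum_\nu m_\nu\, d(Y_\nu).\tag{1}$$

Let $W'$ denote either $W$ or a non-degenerate $Y_\nu$ of positive dimension. Let $Y'$ be its image in $X$ and $d'$ its dimension. We write $\operatorname{vol}$ for the volume of the canonical bundle of a smooth projective model.

**Theorem 1.** *We have $d<\chi$ and $\operatorname{vol}(W')\le(2\chi)^{12d}$.*

**Corollary 1.** *For each $N$ there is a smooth projective morphism of schemes of finite type such that every $W$ with $\chi_W\le N$, over any abelian variety, is birational to one of its fibers.*

*Proof.* Varieties of general type with bounded dimension and volume are birationally bounded [HM], [Ta]. ∎

**Corollary 2.** *Let $\tilde W$ be a smooth projective variety of dimension $d\geq1$ with a generically finite morphism onto a subvariety of general type of an abelian variety. Then $\operatorname{vol}(\tilde W)\le(2\,b_d(\tilde W))^{12d}$.*

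*Proof.* Let $W$ be the Stein factorization. By generic vanishing [KrW], $\chi_W=\dim H^0(X,M\otimes\mathbb L)$ for a general rank one local system $\mathbb L$. By semicontinuity this is at most $\dim IH^d(W)$. By the decomposition theorem, $\dim IH^d(W)\le b_d(\tilde W)$. ∎

**Remark.** The hypothesis on $Y$ cannot be dropped from theorem 1. Following [EL], take double covers $C_i\to E_i$ of three elliptic curves with $2k_i>0$ branch points, and divide $C_1\times C_2\times C_3$ by the diagonal involution. The quotient is finite over $E_1\times E_2\times E_3$. It has $\chi=0$ and volume $24k_1k_2k_3$. We make no claim that the exponent $12$ is optimal.

*The polar curve.* Let $Z$ be the normalization of the component of $W'\times_{Y'}\mathbb P\Lambda_{Y'}$ that dominates $Y'$. The map $\gamma:Z\to\mathbb P(V)$ is generically finite, of degree $e\le\chi$ by (1). The preimage of a general line is a smooth curve. Let $b(W')$ be the degree of the ramification divisor of this curve over the line. With $h=\gamma^*\mathcal O(1)$, adjunction gives
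$$b(W')=(K_{\tilde Z}+gh)\cdot h^{n-1}$$
on any smooth projective model $\tilde Z$ on which $\gamma$ is a morphism.

**Theorem 2.** *We have $b(W')\le64\,(d^2+1)\,\chi^{10}$.*

**Lemma 1.** *We have $d'<e$ and $\operatorname{vol}(W')\le b(W')^{d'}/e^{d'-1}$.*

*Proof.* By [AP], on a variety with a dominant map of degree $e$ to a projective space of the same dimension, every wedge product of $e$ holomorphic one-forms vanishes. This gives $d'<e$.

Take a smooth projective model $\tilde W$ of $W'$ on which the conormal spaces form a subbundle $\mathcal N\subset V\otimes\mathcal O$. For $\pi:\tilde Z=\mathbb P(\mathcal N)\to\tilde W$ we have
$$K_{\tilde Z}+gh=\pi^*\big(K_{\tilde W}-c_1(\mathcal N)\big)+d'h.\tag{2}$$
Since $-c_1(\mathcal N)$ is nef, $\pi^*K_{\tilde W}\cdot h^{n-1}\le b(W')$.

By Fujita approximation [La] we may choose $\tilde W$ so that $K_{\tilde W}$ is the sum of an effective class and a nef class $P$, with $P^{d'}$ arbitrarily close to $\operatorname{vol}(W')$. The numbers $s_i=(\pi^*P)^ih^{n-i}$ are log-concave by the Khovanskii–Teissier inequalities. They satisfy $s_0=e$, $s_1\le b(W')$ and $s_{d'}=P^{d'}$. The claim follows. ∎

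Taking $W'=W$ in lemma 1 gives $d<\chi$. Hence $\chi\ge2$ and $d^2+1\le\chi^2$, so theorem 2 and lemma 1 imply theorem 1.

By (2), $b(W')$ depends on $\mathcal N$ only through its Chern classes. It is therefore unchanged if we embed $X$ in its product with an elliptic curve. So we assume from now on that $Y$ has codimension at least two.

## §2 Degrees of Hodge bundles

A *variation* means an admissible graded-polarizable variation of mixed complex Hodge structure with quasi-unipotent local monodromy. All variations below are summands of complexified rational ones, so the results of [Sa] apply.

Let $\mathbb V$ be a variation on a Zariski open subset of a smooth projective curve. Let $E$ be its canonical extension, whose residues have eigenvalues in $[0,1)$, called *exponents*. Put $E^p=\operatorname{Gr}^p_FE$. Let $\delta^p$ be the degree of $E^p$ plus the sum of all exponents on $E^p$. Put
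$$\delta^{\ge p}=\sum_{q\ge p}\delta^q,\qquad \lambda(\mathbb V)=\sum_pp\,\delta^p=\sum_p\delta^{\ge p}.$$
We use the following standard facts.

* **(F1)** We have $\sum\delta^p=0$ and $\delta^{\ge p}\ge0$. If $\mathbb V$ is pure and $\lambda(\mathbb V)=0$, then its monodromy is unitary [Gr], [Si].
* **(F2)** The $\delta^p$ are additive in exact sequences. They are unchanged by a rank one twist of finite order, and pullback to a finite cover multiplies them by its degree. Each simple constituent of the local system carries a pure variation [De], and $\lambda(\mathbb V)$ is the sum of $\lambda$ over the constituents.
* **(F3)** Let $\mathbb V$ be pure on the complement of a simple normal crossing divisor in a smooth projective surface, with residues $\Gamma_D$. Put $\boldsymbol\lambda=\sum_pp\,\big(c_1(E^p)+\sum_D\operatorname{tr}(\Gamma_D^{ss}|E^p)D\big)$. The degree of $\boldsymbol\lambda$ on a curve outside the boundary is $\lambda$ of the restriction of $\mathbb V$. Its degree on a boundary component is $\lambda$ of the nearby cycles along that component. This follows from [CKS] after passing to a cover with unipotent monodromy.

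**Lemma 2.** *Let $\mathbb V$ be a pure variation on $\mathbb P^1\setminus\Sigma$, with local monodromies $T_x$ and with $E^p=0$ for $p\notin[0,l]$. Then*
$$2\lambda(\mathbb V)\le\tfrac14(l+1)^2\sum_{x\in\Sigma}\operatorname{rk}(T_x-1).$$

*Proof.* We may assume that $\mathbb V$ is irreducible and not constant. Let $r^p=\operatorname{rk}E^p$. Let $\beta_x^p$ be the sum of the exponents on $E^p$ at $x$, and let $n_x^p=\dim\operatorname{Gr}_F^p(\operatorname{im}\Gamma_x)$. Then $n_x^p\ge\beta_x^p$.

The logarithmic de Rham complex computes $H^1(\mathbb P^1\setminus\Sigma,\mathbb V)$ with its Hodge filtration. The quotient of this group by $IH^1$ is $\bigoplus_x\operatorname{coker}(\Gamma_x)(-1)$ [Zu]. Riemann–Roch therefore gives for the Hodge numbers of $IH^1$
$$h^p=\delta^{p-1}-\delta^p-r^{p-1}-r^p+\sum_x\big(n_x^{p-1}-\beta_x^{p-1}+\beta_x^p\big).$$
Hence $\delta^{p-1}-\delta^p\le h^p+r^{p-1}+r^p$, and the sum of the right sides over $p$ is $\sum_x\operatorname{rk}(T_x-1)$. Multiply by $(p-\frac{l+1}2)^2$ and sum over $0\le p\le l+1$. The left sides add up to $2\lambda(\mathbb V)$. ∎

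## §3 A sum rule on ruled surfaces

Put $f(\beta)=\{\beta\}(1-\{\beta\})$. For a quasi-unipotent operator $T$, let $w(T)$ be the sum of $f(\beta)$ over its eigenvalues $e^{2\pi i\beta}$, counted with multiplicity.

Let $\mathbb V$ be a variation on $\mathbb A^1\setminus\{x_1,\dots,x_k\}$ with local monodromies $T_i$. Let $T_\infty=T_1\cdots T_k$ be the monodromy along a large circle. We define
$$\Delta(\mathbb V)=2\lambda(\mathbb V)+\sum_iw(T_i)-w(T_\infty).$$
This is the sum of $\Delta$ over the simple constituents. We call a simple constituent *essential* if at least two of the $T_i$ act nontrivially on it. Every other constituent has rank one and $\Delta=0$.

Now let $B$ be a smooth projective curve, $\mathcal A$ a line bundle of degree $\alpha$ on $B$, and $u_1,\dots,u_k$ distinct sections of $\mathcal A$, called *sheets*. Let $\mathbb V$ be a pure variation on the total space of $\mathcal A$ minus the sheets and finitely many fibers. We use the following notation.

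* $\mathbb V_F$ is the restriction of $\mathbb V$ to a general fiber.
* $\mathbb V_i$ and $\mathbb V_\infty$ are the nearby cycles along $u_i$ and along the section at infinity.
* $H^0$ and $H^1$ are the variations on an open subset of $B$ given by the cohomology of the punctured fibers. Degrees of $H$ mean those of $H^1$ minus those of $H^0$.

A *cluster* $v$ consists of a point $o\in B$, an integer $r_v\ge1$ called its depth, and a class $I_v$ with at least two elements for the equivalence relation $\operatorname{ord}_o(u_i-u_j)\ge r_v$. Let $t$ be a local parameter at $o$ and $i\in I_v$. The nearby cycles of $\mathbb V$ for $t\to0$, in the fiber coordinate $(u-u_i)/t^{r_v}$, form a variation $\mathbb V_v$ on a punctured affine line. Topologically, $\mathbb V_v$ is the restriction of $\mathbb V$ to a disc around the sheets of $I_v$ in a nearby fiber, with smaller discs removed around the classes of depth $r_v+1$.

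**Proposition 1.** *We have*
$$2\lambda(H)+2\lambda(\mathbb V_\infty)+\alpha\,\Delta(\mathbb V_F)=2\sum_i\lambda(\mathbb V_i)+\sum_vr_v\,\Delta(\mathbb V_v).$$

A finite base change multiplies both sides by its degree, because the new clusters have only one puncture and so have $\Delta=0$. The formula therefore extends to multivalued sheets: pass to a cover and divide by its degree. The depths then become rational numbers.

*Proof.* 1) Blow up the ruled surface $\mathbb P(\mathcal A\oplus\mathcal O)$ at the points where sheets meet, until they are disjoint. We obtain $\pi:S\to B$ with reduced fibers and one exceptional curve $S_v$ for each cluster. Let $\sigma_i,\sigma_\infty$ be the sections and $F$ a fiber. Put $K=K_{S/B}$ and $\omega=K+\sigma_\infty+\sum\sigma_i$. Let $\rho_i$ be the number of clusters containing $i$. Then
$$\sigma_\infty^2=-\alpha,\qquad\sigma_i^2=\alpha-\rho_i,\qquad\omega\equiv\sum_i\sigma_i-\sigma_\infty-\alpha F+\sum_vr_vS_v.\tag{3}$$

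The boundary consists of the sections and the special fibers, meaning those that are reducible or were removed. Call $S_v$ a *link* if it meets only two other boundary components. A link meets no section, and $K\cdot S_v=\omega\cdot S_v=0$.

After a base change we may assume two things. The local monodromies of $H^0$ and $H^1$ are unipotent. The monodromy of $\mathbb V$ is unipotent around every component of a special fiber that is not a link. Then $\omega\cdot D=0$ for every boundary component $D$ whose residue $\Gamma_D$ is not nilpotent.

2) For a vector bundle $Q$ on $S$, Riemann–Roch gives
$$\deg R\pi_*Q=\varkappa(Q):=\operatorname{ch}_2(Q)-\tfrac12c_1(Q)\cdot K.$$
Since $\omega\cdot(\omega-K)=0$, we have $\varkappa(Q\otimes\omega)=\varkappa(Q)+c_1(Q)\cdot\omega$.

Let $E$ be the canonical extension of $\mathbb V$ to $S$. The relative logarithmic de Rham complex has graded pieces $E^p\to E^{p-1}\otimes\omega$, and these give
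$$\delta^p(H)=\varkappa(E^{p-1}\otimes\omega)-\varkappa(E^p).$$
Indeed, this follows by induction on $p$ if one computes the Euler characteristic of $\operatorname{Gr}^p_F$ of the cohomology of the open surface twice, with the logarithmic de Rham complexes on $S$ and on $B$ [Sa, §3]. Summation yields
$$\delta^{\ge p+1}(H)=\varkappa(E^p)+c_1(F^pE)\cdot\omega.\tag{4}$$
Summing once more and using 1), we get $\lambda(H)=\varkappa(E)+\boldsymbol\lambda\cdot\omega$.

3) By [EV, appendix B],
$$c_1(E)=-\sum_D\operatorname{tr}(\Gamma_D)D,\qquad 2\operatorname{ch}_2(E)=\sum_D\operatorname{tr}(\Gamma_D^2)D^2+2\sum_{x\in D\cap D'}\operatorname{tr}(\Gamma_D\Gamma_{D'}),$$
where the last sum runs over the crossing points.

A section $\sigma_j$ has $K\cdot\sigma_j=-\sigma_j^2$, and it meets only components with nilpotent residue. So it contributes $-w(T_j)\sigma_j^2$ to $2\varkappa(E)$.

A special fiber contributes $-\sum\operatorname{tr}(\Gamma_D-\Gamma_{D'})^2$, summed over its nodes. Consider a maximal chain of links with $\theta$ nodes, including the two at its ends. We allow $\theta=1$. Let $T$ be the monodromy around the corresponding annulus in a nearby fiber. On a generalized eigenspace of $T$, the exponents along the chain are $\{j\beta\}$ for $0\le j\le\theta$, where $\beta\in[0,1)$ and $\theta\beta\in\mathbb Z$. Their differences equal $\beta-1$ exactly $\theta\beta$ times, and equal $\beta$ otherwise. So the squares add up to $\theta f(\beta)$.

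The nodes correspond to the clusters. Writing $T_{v,\infty}$ for the operator $T_\infty$ of $\mathbb V_v$, we obtain
$$2\varkappa(E)=-\sum_iw(T_i)\sigma_i^2-w(T_\infty)\sigma_\infty^2-\sum_vw(T_{v,\infty}).\tag{5}$$

4) Each puncture of $\mathbb V_v$ is a single sheet or a cluster of depth $r_v+1$. Therefore
$$\sum_vr_v\big(\Delta(\mathbb V_v)-2\lambda(\mathbb V_v)\big)=\sum_i\rho_iw(T_i)-\sum_vw(T_{v,\infty}).$$
Insert (3) and (5) in $2\lambda(H)=2\varkappa(E)+2\boldsymbol\lambda\cdot\omega$, and evaluate $\boldsymbol\lambda$ by (F3). This gives the formula. ∎

**Example.** The roots of $x^3+tx=u$ define a local system with one essential cluster, of depth $3/2$. There $\Delta=\frac14+\frac14-\frac49=\frac1{18}$. So an ordinary cusp contributes $\frac1{12}$, the constant in the identity of Libgober and Wood.

## §4 Positivity of the local terms

**Proposition 2.** *Let $\mathbb V$ be a pure, irreducible and essential variation on a punctured affine line. Suppose all eigenvalues of the $T_i$ and of $T_\infty$ have order at most $m$. Then $\Delta(\mathbb V)\ge2/m^4$. In particular, $\Delta\ge0$ for every variation.*

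*Proof.* We may assume that all $T_i\ne1$, so $k\ge2$.

1) For rational $s\in(0,1)$, consider $\mathbb V\otimes(u-z)^s$, with exponent $s$ along $u=z$. Let $H_s$ be its fiberwise cohomology over the $z$-line. Here $H^0=0$.

This is the situation of §3, with $B=\mathbb P^1$, $\mathcal A=\mathcal O(1)$ and sheets $x_1,\dots,x_k,z$. The clusters all have depth one. They are $\{x_i,z\}$ at $z=x_i$ and $\{x_1,\dots,x_k\}$ at $z=\infty$. Hence $\sigma_i^2=\sigma_\infty^2=-1$ and $\sigma_z^2=1-k$.

The function $u$ extends to a morphism $S\to\mathbb P^1$. Its general fiber $U$ has $U^2=U\cdot K=0$ and $U\cdot\sigma_z=U\cdot\omega=1$, and it misses the other sections. We make the base change of §3 and divide all numbers by its degree. Then $U$ meets no vertical component with a nonzero exponent.

Filter the $p$-th Hodge bundle of $\mathbb V$ by parabolic line bundles. Consider one of them, with parabolic degree $\delta$, exponents $\beta_i$ at $x_i$, and exponent $-\beta_\infty$ modulo $\mathbb Z$ at infinity. Thus $\delta\equiv\sum\beta_i-\beta_\infty$ modulo $\mathbb Z$. It gives a line subquotient of the Hodge bundle on $S$, of class $\delta U-\sum\beta_DD$, where the $\beta_D$ are the induced exponents.

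The computation of (5) applies to the class $-\sum\beta_DD$. With $q_s(\beta)=f(\beta)+f(s)-f(\beta+s)$, it gives
$$\varkappa\Big(\delta U-\sum\beta_DD\Big)=-s\delta+\tfrac12\Big(\sum_iq_s(\beta_i)-q_s(\beta_\infty)\Big).$$
Also, the last term of (4) equals $\delta^{\ge p}(\mathbb V)$. So (4) shows that $\delta^{\ge p+1}(H_s)$ equals
$$G(p+s):=(1-s)\,\delta^{\ge p}+s\,\delta^{\ge p+1}+\tfrac12\sum\Big(\sum_iq_s(\beta_i)-q_s(\beta_\infty)\Big).$$
Here the $\delta^{\geq p}$ are those of $\mathbb V$, and the outer sum runs over the line bundles in its $p$-th Hodge bundle.

2) We use this formula for all real $s\in[0,1]$ and all $p\in\mathbb Z$. It defines a continuous function $G$ on $\mathbb R$ with compact support, and $G\ge0$ by (F1). Since $\int_0^1q_s(\beta)\,ds=f(\beta)$, we have
$$\Delta(\mathbb V)=2\int_{\mathbb R}G.$$

The derivative of $\frac12q_s(\beta)$ in $s$ is $\{\beta+s\}-s$, which is congruent to $\beta$ modulo $\mathbb Z$. So $G$ is piecewise linear with integer slopes. Its breakpoints are rational numbers with denominator at most $m$, so they are at least $m^{-2}$ apart.

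Suppose $G\ne0$. Then $G$ has slope at least $1$ on an interval of length $m^{-2}$, and slope at most $-1$ on another such interval. Since $G\geq0$, this gives $\int G\ge m^{-4}$, as required.

3) It remains to exclude $G=0$. In that case $\lambda(\mathbb V)=\sum_pG(p)=0$, so $\mathbb V$ is unitary. Moreover, the slope of $G$ has no jumps. Hence the eigenvalues $\neq1$ of $T_\infty$ are exactly those of the $T_i$ taken together, with multiplicities.

Let $A_i=\operatorname{im}(1-T_i)$. These spaces span $\mathbb V$ by irreducibility, and $\sum\dim A_i=\operatorname{rk}(1-T_\infty)\le\operatorname{rk}\mathbb V$. So the sum map $\iota:\bigoplus A_i\to\mathbb V$ is bijective.

Expanding the product $T_1\cdots T_k$ gives $1-T_\infty=\iota J\iota^*$. Here $\iota^*$ consists of the orthogonal projections onto the $A_i$, and $J$ is block triangular with diagonal blocks $(1-T_i)|A_i$. Comparing determinants and using the equality of eigenvalues, we find $\det(\iota^*\iota)=1$.

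The positive matrix $\iota^*\iota$ has identity blocks on its diagonal. By the equality case of Hadamard's inequality, the $A_i$ are mutually orthogonal. Then each $A_i$ is stable under all $T_j$. This contradicts irreducibility, because $k\ge2$. ∎

## §5 Colliding sheets

Let $N$ be a rational perverse sheaf near the origin of the $(t,u)$-plane, with generic local system $\mathbb V$. Assume that its characteristic variety lies in the union of the zero section and the conormal variety of a curve, and that no branch of this curve is tangent to $t=0$. The branches are given by Puiseux series $u_i(t)=O(t)$, so all the sheets form one class at depth $1$.

We count each sheet with its multiplicity in the characteristic cycle. This multiplicity bounds $\operatorname{rk}(T_i-1)$. For small $t\ne0$, put $N_t=N|_{\{t\}\times\mathbb C}[-1]$. The spaces $\Phi_t=\bigoplus_i\phi_{u-u_i(t)}N_t$ form a local system $\Phi$ on the punctured $t$-disc.

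**Lemma 3.** *If the monodromy of $\Phi$ is not unipotent, then some $\mathbb V_v$ has an essential constituent.*

*Proof.* Let $\mathbb D$ be a closed disc with rightmost point $y$, and let $P$ be a perverse sheaf that is smooth near $\partial\mathbb D$. Put $\Psi(\mathbb D,P)=H^0(\mathbb D,\{y\};P)$. This functor is exact and kills constant sheaves. If $P$ has a single singular point, it gives the vanishing cycles at that point.

For each depth $r$, surround each class of sheets by a disc centered at its barycenter, of radius $|t|^{r-\epsilon}$ with $\epsilon>0$ small. Let $\Psi_r$ be the local system on the punctured $t$-disc given by the sum of $\Psi(\mathbb D,N_t)$ over these discs. For large $r$ we have $\Psi_r=\Phi$. The local system $\Psi_1$ is trivial: it can be computed on a fixed disc, and $t$ is non-characteristic for $N$.

Suppose no $\mathbb V_v$ has an essential constituent. It suffices to show that the semisimplification of $\Psi_r$ does not change at a depth where classes split.

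Let $\mathbb D$ be the disc of a class $v$, and contract the discs of its subclasses to points. The direct image $P$ of $N_t$ is perverse, with generic local system $\mathbb V_v$. By assumption, each simple constituent of $P$ has at most one singular point. So each layer of the socle filtration of $P$ is canonically the direct sum of a constant part and of parts with exactly one singular point.

On a part with one singular point, $\Psi(\mathbb D,-)$ is identified with the vanishing cycles at that point, by a path that starts horizontally to the right. The filtration, the decomposition and these identifications are all compatible with transport in $t$. Hence the two local systems have isomorphic associated graded objects. ∎

**Lemma 4.** *Assume one of the following conditions.*

*(i) There are at most $\mu$ sheets, counted with multiplicity.*

*(ii) One branch is a smooth graph $u=u_0(t)$, of arbitrary multiplicity. The other branches, counted with multiplicity, have total intersection number at most $\mu$ with it.*

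*Suppose a root of unity of order $m$ is an eigenvalue of some $T_j$ or of $T_\infty$ on an essential constituent of some $\mathbb V_v$. Then Euler's function satisfies $\varphi(m)\le\mu$.*

*Proof.* In case (i), the operator $T$ in question is defined over $\mathbb Q$ on $\mathbb V$, and $\operatorname{rk}(T-1)\le\mu$. The claim follows.

In case (ii), change coordinates so that $u_0=0$. Take a small polydisc whose radius in $u$ is much smaller than its radius in $t$. The projection to $u$ then fibers the complement of the curve over the punctured $u$-disc. Its fibers are discs with at most $\mu$ punctures, counted with multiplicity.

The invariants under the fundamental group of a fiber form a rational sub-local system $\mathbb V'\subset\mathbb V$ of corank at most $\mu$. It is pulled back from the punctured $u$-disc, so it contributes no essential constituent to any $\mathbb V_v$. Thus all essential constituents come from $\mathbb V/\mathbb V'$, which is defined over $\mathbb Q$ and has rank at most $\mu$. ∎

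## §6 The proof of theorem 2

The integrals of one-forms are not algebraic functions. We approximate them by a fixed linear system on high étale covers.

Fix a symmetric very ample line bundle $L$ on $X$ that separates $3$-jets at any two points. For an integer $k$, pull back $W$, $M$, $Z$ and the $\Lambda_{Y_\nu}$ under multiplication by $k$. We keep the notation, but $\chi$, $d(Y_\nu)$ and $b=b(W')$ retain their original values. The local structure of the characteristic cycle and of the Gauß mappings does not change. We write $O$ for any quantity bounded by a constant times $k^{2g-2}$.

**1) Curves of tangency.** Let $Z_\nu$ be the normalization of $\mathbb P\Lambda_{Y_\nu}$. A point $z$ of $Z$ or $Z_\nu$ lies over a pair $(x,[\xi])$. We call $s\in|L|$ *tangent* at $z$ if $s(x)=0$ and $ds(x)\in\mathbb C\xi$. The pairs $(z,s)$ with $s$ tangent at $z$ form projective bundles $\mathcal I\to Z$ and $\mathcal I_\nu\to Z_\nu$, of dimension $\dim|L|-1$. They are generically finite over their images in $|L|$.

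Choose a general net $\mathbb P^2\subset|L|$ with a general basis $s_0,s_1,s_2$. Its preimages in $\mathcal I$ and $\mathcal I_\nu$ are smooth curves $C$ and $C_\nu$. Let $\mathcal D\subset\mathbb P^2$ be the union of the images of the $C_\nu$. Dimension counts show the following.

* No base point of the net lies under a point of these curves.
* No member of the net vanishes to second order at a point of $Y$. Here we use that $Y$ has codimension at least two.

Write the members of the net as $s_1+ts_2-us_0$. This identifies $\mathbb P^2\setminus\{s_0\}$ with the total space of $\mathcal O(1)$ over the $t$-line. The branches of $\mathcal D$ are multivalued sheets in the sense of §3.

Let $\eta$ be the hyperplane class of $\mathbb P^2$. Tangency is the vanishing of a section of $\mathcal J\otimes\eta$, where $\mathcal J$ is an extension of $L$ by $(V/\mathcal O(-1))\otimes L$. So the class of $C$ is $c_{g-1}(\mathcal J)\eta+c_{g-2}(\mathcal J)\eta^2$, and likewise for $C_\nu$.

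The cover has degree $k^{2g}$, and $L$ is numerically $k^{-2}$ times the pullback of $L$. Hence every intersection number involving $L$ is $O$. Modulo $L$ we have $c(\mathcal J)=(1-h)^{-1}$. Adjunction gives
$$\eta\cdot C_\nu=k^{2g}d(Y_\nu)+O,\qquad L\cdot C_\nu=O,\qquad\deg(K_C+2\eta)=k^{2g}b+O.\tag{6}$$

Since $\xi$ annihilates $dx$ on a conormal variety, we have on $C$ and on each $C_\nu$
$$s_0(x)\,du=s_2(x)\,dt.\tag{7}$$
So the ramification divisor of $t$ on $C$ is $R+\operatorname{div}s_0(x)$, where $R$ is the vanishing divisor of the differential of $C\to\mathbb P^2$. As $s_0$ is general, $s_0(x)\ne0$ on the support of $R$. From (6) we get
$$\deg R=k^{2g}b+O.\tag{8}$$

**2) The variation.** Pull $M$ back to the universal member of the net, with the shift that makes it perverse. Let $N$ be the middle perverse cohomology sheaf of its direct image on $\mathbb P^2$. This underlies a pure rational Hodge module. Outside $\mathcal D$ it is the variation $\mathbb V$ with fibers $IH^{d-1}(a^{-1}\{s=0\})$, whose Hodge types lie in $[0,d-1]$.

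We use the standard rules for characteristic cycles and vanishing cycles under direct images [Gi], [KS]. Apart from the zero section, the characteristic cycle of $N$ is the conormal cycle of $\sum m_\nu C_\nu$, pushed forward to $\mathbb P^2$. For general $t$, the vanishing cycles of $N_t$ are those of $M$ at the stratified critical points of $(s_1+ts_2)/s_0$.

**3) The global bound.** Apply proposition 1 to $\mathbb V$, with $\alpha=1$. Since $s_0\notin\mathcal D$, we have $\lambda(\mathbb V_\infty)=0$.

On a general line through $s_0$, the sum of the $\operatorname{rk}(T_i-1)$ is at most $\sum m_\nu\,\eta\cdot C_\nu$. By (1) and (6) this is $k^{2g}\chi+O$. Lemma 2 and the inequality $f\le\frac14$ give
$$\Delta(\mathbb V_F)\le\tfrac14(d^2+1)\chi\,k^{2g}+O.$$

Let $IH^1$ be the variation formed by the intersection cohomology of the lines through $s_0$ with coefficients in $\mathbb V$. The quotient $H^1/IH^1$ embeds, up to a Tate twist, in a quotient of $\mathbb V_\infty\oplus\bigoplus\mathbb V_i$. So (F1) and (F2) give $\lambda(H)\le\lambda(IH^1)+\sum\lambda(\mathbb V_i)$.

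The Hodge types of $IH^1$ lie in $[0,d]$. Its vanishing cycles come only from the lines through $s_0$ that are tangent to $\mathcal D$. These tangencies are simple, and by (7) their number, with multiplicities, is at most $\sum m_\nu L\cdot C_\nu=O$. Lemma 2 gives $\lambda(IH^1)=O$. Altogether,
$$\sum_vr_v\Delta(\mathbb V_v)\le\tfrac14(d^2+1)\chi\,k^{2g}+O.\tag{9}$$
All terms on the left are nonnegative by proposition 2.

**4) The points of $R$.** Let $Z^\circ\subset Z$ be the open set over which $Y'$ is smooth, $W'\to Y'$ is étale, and no other $\mathbb P\Lambda_{Y_\nu}$ passes. The locus where $\mathcal I\to|L|$ is not immersive has two types of divisorial components.

* **Type I.** The closure of the locus over $Z^\circ$ where $s|_{Y'}$ has a degenerate Hessian.
* **Type II.** The preimage of a prime divisor $E\subset Z\setminus Z^\circ$.

The net is general, so each point $(z,s)$ of $R$ is a general point of one of these components, and $C$ is transversal to that component there.

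Such a member $s$ has no tangency other than at $(x,[\xi])$. Indeed, a tangency at a second point of $X$ imposes $g$ independent further conditions, while that point and its covector move in only $g-1$ dimensions. At $x$ itself, $[\xi]$ is determined by $ds(x)\ne0$. In view of (7) and $s_0(x)\ne0$, the sheaf $N$ satisfies the assumptions of §5 near $s$.

At a point of type II, the Hessian of $s/s_0$ at $x$ is general. The graphs of symmetric matrices are dense in the Lagrangian Grassmannian. So the graph of $d(s/s_0)$ meets the tangent cone of each $\Lambda_{Y_\nu}$ only in its vertex. By [Fu, 12.4], the number of sheets of $C_\nu$ near $s$ is then the multiplicity of $\Lambda_{Y_\nu}$ at $(x,\xi)$. In particular, it is bounded independently of $k$.

If $\dim\gamma(E)<n-1$, then $E\cdot h^{n-1}=0$, so $C$ has only $O$ points over $E$. These points contribute $O$ to $\deg R$, and we discard them. Call a point $s\in\mathbb P^2$ *good* if it lies under one of the remaining points of $R$.

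**5) Claim.** *At a good point, lemma 4 applies with $\mu=2\chi$, and the part of $R$ over that point has degree at most $2\chi$.*

For type I, the function $s|_{Y'}$ has an $A_2$ singularity. There are two sheets, each of multiplicity at most $\chi$ by (1). This proves the claim in that case.

For type II, the image $\gamma(E)$ is a hypersurface. Let $\vartheta$ be a local equation for it. From now on we view $E$ inside $X\times\mathbb P(V)$. Call a component of the characteristic variety *moving* if it dominates $\mathbb P(V)$.

*(a) The moving components.* Since $E$ is not contracted, $\gamma$ is finite on each moving component near the general point $(x,[\xi])$ of $E$. By (1), the local degrees of $\gamma$ there, weighted by the $m_\nu$, add up to at most $\chi$. The multiplicity of a component is at most its intersection multiplicity with the constant section $\xi$, and this is the local degree of $\gamma$. So by 4), the moving components give at most $\chi$ sheets, counted with multiplicity.

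This bounds the part of $R$ over $s$. If only moving components contain $E$, it also gives condition (i) of lemma 4.

*(b) The other components.* Suppose a non-moving component contains $E$. By [We] it is stable under a nonzero abelian subvariety $X'$, so its Gauß image lies in $\mathbb P(T_0(X')^\perp)$. This image contains the hypersurface $\gamma(E)$. Hence $X'$ is an elliptic curve and $\gamma(E)=\mathbb P(T_0(X')^\perp)$.

Now $\gamma$ is generically finite on $E$ and constant on $X'$-orbits, so the component equals $X'+E$. It is therefore unique, it is smooth at the general point of $E$, and $\vartheta$ vanishes on it. By 4) it gives a single smooth branch $u=u_0(t)$. We have no bound for the multiplicity of this branch, so we bound its contact with the others.

*(c) The contact order.* Complete $s_0$ to a basis $(s_j)$ of $H^0(X,L)$, and put $f_y=\sum_{j\ge1}y_js_j/s_0$. Near the parameter corresponding to $s$, the non-moving component gives one critical point $x_0(y)$ of $f_y$. This point and its critical value $u_0(y)$ are holomorphic in $y$.

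Consider one branch of a moving $Z_\nu$ along $E$. The pairs $(z,y)$ with $df_y(x)\in\mathbb C\xi$ form a smooth germ, in which $E$ defines a divisor $\tau=0$. In suitable coordinates the projection to $y$ is $(\tau,y')\mapsto(\tau^\varepsilon,y')$. Here $\varepsilon$ is the number of sheets that this branch contributes.

Put $u=f_y(x)$. On $\tau=0$ we have $x=x_0(y)$ and $u=u_0(y)$. As in (7),
$$d(u-u_0)=\sum_j\Big(\frac{s_j}{s_0}(x)-\frac{s_j}{s_0}(x_0(y))\Big)dy_j.$$
Suppose $u-u_0$ vanishes to order at least $c$ along $\tau=0$. Then all coefficients on the right vanish to order at least $c-\varepsilon$. Since $L$ is very ample, so does $x-x_0(y)$. Since $\vartheta(df_y(x_0(y)))=0$, so does $\vartheta(df_y(x))$. Therefore
$$\operatorname{ord}_\tau(u-u_0)\le\varepsilon+\operatorname{ord}_E\vartheta.$$

The left side is the intersection number of the corresponding branch of $C_\nu$ with $u=u_0(t)$, because the net is general. The number $\operatorname{ord}_E\vartheta$ is the local degree of $\gamma$ on the chosen branch of $Z_\nu$. Sum over the branches with the weights $m_\nu$. By (a), the total is at most $\chi+\chi$. This is condition (ii) of lemma 4, and the claim is proved.

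**6) Conclusion.** At a good point, $t$ is ramified on some branch of $C$. On the punctured branch, the vanishing cycles of $M$ give a nonzero local system whose direct image under $t$ is a summand of $\Phi$. For $W'=W$, this is the rank one system of vanishing cycles at the Morse points on $W$. For $W'=Y_\nu$, it has rank $m_\nu$.

The direct image of a nonzero local system under a nontrivial cyclic cover has an eigenvalue different from $1$. So lemma 3 gives a cluster $v$ over the good point, with $r_v\ge1$, such that $\mathbb V_v$ has an essential constituent.

By the claim and lemma 4, the eigenvalues of this constituent have orders $m$ with $\varphi(m)\le2\chi$. Since $\varphi(m)\ge\sqrt m$ for $m>6$, and $\chi\ge2$, we get $m\le4\chi^2$. Proposition 2 now gives
$$r_v\Delta(\mathbb V_v)\ge\frac1{128\chi^8}.$$

Different good points give different clusters. By (9), the number of good points is at most $32(d^2+1)\chi^9k^{2g}+O$. Each of them accounts for at most $2\chi$ in $\deg R$. So (8) yields
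$$k^{2g}b\le64\,(d^2+1)\,\chi^{10}\,k^{2g}+O.$$
Divide by $k^{2g}$ and let $k\to\infty$. This proves theorem 2, and with it theorem 1. ∎

## References

[AM] Akdenizli M., Memariansorkhabi S., *Euler characteristics of perverse sheaves on complex ball quotients*. arXiv:2611.31124.

[AP] Alzati A., Pirola G. P., *On the holomorphic length of a complex projective variety*. Arch. Math. 59 (1992).

[BCT] Bisi C., Cascini P., Tasin L., *Forms and complex manifolds*. arXiv:2511.06484.

[Ch] Chiodo A., *Towards an enumerative geometry of the moduli space of twisted curves and r-th roots*. Compos. Math. 144 (2008).

[CKS] Cattani E., Kaplan A., Schmid W., *Degeneration of Hodge structures*. Ann. of Math. 123 (1986).

[CT] Cascini P., Tasin L., *On the Chern numbers of a smooth threefold*. Trans. Amer. Math. Soc. 370 (2018).

[De] Deligne P., *Un théorème de finitude pour la monodromie*. In: Discrete groups in geometry and analysis, Birkhäuser (1987).

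[DS] Dettweiler M., Sabbah C., *Hodge theory of the middle convolution*. Publ. RIMS 49 (2013).

[EL] Ein L., Lazarsfeld R., *Singularities of theta divisors and the birational geometry of irregular varieties*. J. Amer. Math. Soc. 10 (1997).

[EV] Esnault H., Viehweg E., *Logarithmic de Rham complexes and vanishing theorems*. Invent. Math. 86 (1986).

[FK] Franecki J., Kapranov M., *The Gauss map and a noncompact Riemann–Roch formula for constructible sheaves on semiabelian varieties*. Duke Math. J. 104 (2000).

[Fu] Fulton W., *Intersection theory*. Springer (1984).

[Gi] Ginsburg V., *Characteristic varieties and vanishing cycles*. Invent. Math. 84 (1986).

[GL] Green M., Lazarsfeld R., *Deformation theory, generic vanishing theorems, and some conjectures of Enriques, Catanese and Beauville*. Invent. Math. 90 (1987).

[Gr] Griffiths Ph., *Periods of integrals on algebraic manifolds, III*. Publ. Math. IHÉS 38 (1970).

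[He] Hertling C., *Frobenius manifolds and moduli spaces for singularities*. Cambridge University Press (2002).

[HM] Hacon C., McKernan J., *Boundedness of pluricanonical maps of varieties of general type*. Invent. Math. 166 (2006).

[KrW] Krämer T., Weissauer R., *Vanishing theorems for constructible sheaves on abelian varieties*. J. Algebraic Geom. 24 (2015).

[KS] Kashiwara M., Schapira P., *Sheaves on manifolds*. Springer (1990).

[La] Lazarsfeld R., *Positivity in algebraic geometry I, II*. Springer (2004).

[LW] Libgober A., Wood J., *Uniqueness of the complex structure on Kähler manifolds of certain homotopy types*. J. Differential Geom. 32 (1990).

[Mo] Mordant T., *Griffiths heights and pencils of hypersurfaces*. arXiv:2212.11019.

[Sa] Saito M., *Mixed Hodge modules*. Publ. RIMS 26 (1990).

[Si] Simpson C., *Harmonic bundles on noncompact curves*. J. Amer. Math. Soc. 3 (1990).

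[Ta] Takayama S., *Pluricanonical systems on algebraic varieties of general type*. Invent. Math. 165 (2006).

[We] Weissauer R., *On subvarieties of abelian varieties with degenerate Gauß mapping*. arXiv preprint (2011).

[Zu] Zucker S., *Hodge theory with degenerating coefficients: $L_2$ cohomology in the Poincaré metric*. Ann. of Math. 109 (1979).
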